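\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\one}{\mathbf{1}}

\title{On truthful cost minimization with two parameters per agent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study polynomial-time truthful mechanisms for buying a cheap
solution from agents with private costs. Nisan and Ronen ruled out
VCG-based approximation mechanisms for such problems and left other
mechanisms open. We show that, unless $\mathrm{P}=\mathrm{NP}$, no
deterministic truthful polynomial-time mechanism buys a constrained
shortest path within a factor $2^{\mathrm{poly}(N)}$ of the optimum,
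where $N$ is the number of edges, even if every agent owns just two
edges. With one edge per agent there is a truthful FPTAS. The same
lower bound holds for non-metric facility location with private
opening and service costs and two facilities per agent, on instances
that have a simple $4$-approximation algorithm. The proof adapts the
method that Christodoulou, Koutsoupias and Kov\'acs developed for
truthful scheduling. Twin elements make the mechanism linear on
selected two-player instances, and a locality property then shows that
one of its thresholds reveals an exact optimum.
\end{abstract}

\section{Introduction}

A buyer who needs a route through a network, or plants to serve a set
of clients, often has to obtain the parts from firms whose costs are
private. A mechanism is truthful if no firm can gain by misreporting
these costs. For the objective of total cost, the
Vickrey--Clarke--Groves (VCG) mechanism is truthful and optimal.
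However, it needs an exact optimum, which is often NP-hard to compute.

Nisan and Ronen~\cite{NR07} investigated whether an approximation
algorithm can replace the exact one. For a broad class of cost
minimization problems, including multicast routing, they proved that a
truthful VCG-based mechanism is either optimal or has unbounded
approximation ratio. Their theorem does not cover mechanisms of other
kinds, and these can do very well when each agent has one private
number. For example, Briest, Krysta and V\"ocking~\cite{BKV11} gave a
truthful FPTAS for constrained shortest path with one edge per agent.
This leaves the following question.

\begin{question}\label{q}
When agents have several private costs, can mechanisms that are not
based on VCG achieve reasonable approximation ratios for such problems
in polynomial time?
\end{question}

If one agent owns an entire NP-hard instance, a short argument gives a
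negative answer (Proposition~\ref{prop:large}). The difficulty then
lies in finding that agent's own best response. The substantial case
is the one in which every agent has only a few options, so that any
hardness must come from the interaction of many agents.

\subsection{Our result}

We show that the answer is negative as soon as each agent has a second
private cost. Throughout, $N$ is the total number of private costs in
an instance.

\begin{theorem}\label{thm:path}
Let $c$ be any constant. Unless $\mathrm{P}=\mathrm{NP}$, no
deterministic truthful polynomial-time mechanism for constrained
shortest path has approximation ratio $2^{N^c}$, even on
series-parallel networks in which every agent owns two edges.
\end{theorem}

By~\cite{BKV11}, the number two cannot be lowered. The same proof
applies to facility location, which is multicast routing in a directed
network of depth two.

\begin{theorem}\label{thm:fl}
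The same lower bound holds for non-metric facility location with
private opening and service costs, even if every agent owns two
facilities and every client can use at most four facilities.
\end{theorem}

Without incentives, these instances have a $4$-approximation: solve
the standard linear relaxation and send each client to a facility that
serves at least a quarter of it. To our knowledge, no lower bound
beyond the algorithmic one was known for general truthful mechanisms
for either problem. We assume no anonymity, non-bossiness, continuity
or scale invariance, and the payments need not be computable.

\paragraph{Other objectives and randomization.}
Both theorems hold for minimizing the largest cost of an agent, since
this objective is within a factor $N$ of the total cost. They also
hold for the expected ratio of universally truthful mechanisms that
toss $\mathrm{poly}(N)$ fair coins. Indeed, fixing the coins gives a
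deterministic truthful mechanism and multiplies the ratio by at most
$2^{\mathrm{poly}(N)}$.

\paragraph{Scope.}
The mechanism has to buy a solution, that is, a path or an assignment
of the clients. This matters. If it may also pay for edges that it
does not use, then ratio $N+1$ becomes achievable in the setting of
Theorem~\ref{thm:path} (Proposition~\ref{prop:redundant}). We do not
determine the best ratio in that model. Our results also leave open
truthfulness in expectation and metric facility location.

\subsection{Overview of the techniques}

We follow the plan of Christodoulou, Koutsoupias and
Kov\'acs~\cite{CKK20}. They arrange machines in a star and give each
leaf a pair of twin tasks. They characterize the mechanism between the
center and one leaf, prove that the slopes of its boundaries do not
depend on the center's other costs, and derive a locality property.
They use this structure to show that no truthful mechanism is accurate
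for the makespan. For total cost an accurate mechanism exists, and we
use the same structure to extract a hard computation from it.

\paragraph{Two-player characterization.}
We start with an instance of a hard problem and give each of its
agents, the \emph{leaves}, one additional \emph{twin} element. A new
agent, the \emph{root}, can replace either the original instance or
the original instance together with all the twins. Suppose that large
costs exclude every original solution but one. Then the root and a
leaf of that solution share three outcomes, and truthfulness makes the
root's prices affine in the leaf's costs. Moreover, an original
element and the twin have the same slope.

\paragraph{From two players to an exact optimum.}
The twins' slopes can be measured at a boundary where no original
element is bought. We deduce that all the original solutions have the
same slopes. Every leaf, even one outside the current solution, loses
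her twin when the root takes over completely. This lets us exclude
solutions one element at a time without triggering a takeover, however
the mechanism reshuffles the other leaves. It follows that the root's
price for replacing the original instance is almost exactly a weighted
optimum of that instance. Binary search recovers both the weights and
this price.

\subsection{Related work}

The closest earlier result is that of Nisan and Ronen~\cite{NR07}.
Dughmi and Roughgarden~\cite{DR14} extended it to mechanisms that
optimize over a fixed range of distributions. On the positive side,
Minooei and Swamy~\cite{MS12} gave truthful mechanisms for vertex
cover with agents who own several vertices, and a
truthful-in-expectation mechanism for metric facility location with
public service costs.

Roberts~\cite{Rob79} proved that on unrestricted domains every
truthful rule with at least three outcomes is affine. Here an agent is
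indifferent between all solutions that use the same elements of hers,
so his theorem does not apply. For auctions, Lavi, Mu'alem and
Nisan~\cite{LMN03} obtained characterizations and computational
hardness under an independence assumption on the mechanism. Two-player
characterizations appear in~\cite{DS08,CKV08,CKK20}.
Section~\ref{sec:char} is a three-outcome variant of these and uses
the usual reduction to Cauchy's equation. The new part of our proof is
the passage to many agents in Section~\ref{sec:lb}.

Gaps between efficient algorithms and efficient truthful mechanisms
are known for public projects~\cite{PSS08} and combinatorial
auctions~\cite{DV16,AKSW20}; see also Qiu~\cite{Qiu26} for
dominant-strategy protocols. Those gaps are at most polynomial, and
they use valuations with many parameters.

\subsubsection{Further related work}

The approach of~\cite{CKK20} led to a proof of the Nisan--Ronen
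conjecture on makespan minimization~\cite{CKK23}. Linear lower bounds
for truthful-in-expectation scheduling were obtained
recently~\cite{ACKKS26,Li26,WXZ26}. These bounds hold regardless of
running time, and they do not concern total cost.

\section{Preliminaries}

An instance consists of a set $E$ of $N$ elements, a partition of $E$
into sets $E_i$ owned by the agents, and a family of subsets of $E$
called \emph{solutions}. All of this is public. Each element has a
nonnegative rational cost $c_e$, known only to its owner. We write
$c(S)=\sum_{e\in S}c_e$. Our instances are \emph{monopoly-free}: for
each agent, some solution contains none of her elements.

In \emph{constrained shortest path}, the elements are the edges of a
directed graph with public delays. The solutions are the source--sink
paths whose total delay is at most a public bound.

In \emph{facility location}, each client has a public list of
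facilities that can serve it. The owner of a facility owns an opening
element for it and a service element for each client that it can
serve. A solution assigns each client to one facility. It consists of
the corresponding service elements and the opening elements of the
facilities that serve at least one client.

\paragraph{Mechanism design setting.}
A mechanism maps reported costs to a solution and a payment for each
agent. An agent's \emph{bundle} is the set of her elements in the
solution. Her utility is her payment minus the true cost of her
bundle. The mechanism is \emph{truthful} if reporting her true costs
maximizes her utility, whatever the others report. It has
\emph{approximation ratio} $\rho$ if the cost of its solution is
always at most $\rho$ times the minimum. It is \emph{polynomial-time}
if it computes the solution in time polynomial in the binary length of
the input.

\paragraph{Weak monotonicity.}
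Fix the reports of the other agents. Suppose that an agent receives
bundle $A$ when she reports $c$, and $A'$ when she reports $c'$.
Adding the two truthfulness inequalities gives
\begin{equation}\label{eq:wmon}
(c'-c)(A')\le(c'-c)(A).
\end{equation}
The following consequence goes back to Nisan and Ronen~\cite{NR01}.

\begin{lemma}\label{lem:tool}
Suppose that $c'\le c$ on $A$ and $c'\ge c$ on the agent's other
elements. Then $A'$ contains every element whose cost strictly fell,
and no element whose cost strictly rose.
\end{lemma}

\begin{proof}
The set $A$ minimizes $c'-c$ over all subsets of her elements.
By~\eqref{eq:wmon}, so does $A'$.
\end{proof}

\section{Characterization for two players}\label{sec:char}

\subsection{Basic definitions}

Consider two players, the root and a leaf, and three outcomes with the
following costs.
\[
\begin{array}{c|ccc}
\text{outcome}&0&1&2\\\hline
\text{root}&0&t_1&t_2\\
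\text{leaf}&y+z&z&0
\end{array}
\]
The root reports positive rationals $t_1,t_2$. The leaf reports a
rational point $(y,z)\in I\times J$, where $I$ and $J$ are bounded
open intervals.

Fix the leaf's report in a truthful mechanism. The root's payment then
depends only on the outcome. If she can obtain all three outcomes,
define the \emph{price} $\pi_k$ as her payment in outcome $k$ minus
her payment in outcome $0$. The outcome chosen maximizes $\pi_k-t_k$,
where $\pi_0=t_0=0$. We call the prices \emph{ordered} if
$0<\pi_1\le\pi_2$.

\begin{lemma}\label{lem:separate}
Let $\pi,\pi'$ be ordered prices, and let $k<l$ satisfy
$\pi_l-\pi_k>\pi'_l-\pi'_k$. Then some report of the root yields
outcome $l$ under $\pi$ and outcome $k$ under $\pi'$.
\end{lemma}

\begin{proof}
Choose a rational $q$ strictly between the two differences, so that
$q>0$. If $k=0$, set $t_l=q$ and make the other cost exceed all the
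prices. If $(k,l)=(1,2)$, choose $t_1<\min(\pi_1,\pi'_1)$ and set
$t_2=t_1+q$. In each case the stated outcomes are the unique
maximizers.
\end{proof}

\subsection{The main characterization result}

\begin{theorem}\label{thm:char}
Suppose that a truthful mechanism has ordered prices for every report
of the leaf. Then there are constants $\lambda\ge0$, $\alpha$ and
$\beta$ such that
\[
\pi_1=\lambda y+\alpha,\qquad \pi_2-\pi_1=\lambda z+\beta.
\]
\end{theorem}

\begin{proof}
Put $b=\pi_2-\pi_1$, and let $(g,\ell)$ be any of the three pairs
\[
(\pi_1,\ y),\qquad(b,\ z),\qquad(\pi_2,\ y+z).
\]
In each pair, $g=\pi_l-\pi_k$ for some $k<l$, and $\ell$ is the leaf's
cost in outcome $k$ minus her cost in outcome $l$. For any two reports
$u,u'$ of the leaf,
\begin{equation}\label{eq:order}
\ell(u)<\ell(u')\quad\Longrightarrow\quad g(u)\le g(u').
\end{equation}
Otherwise Lemma~\ref{lem:separate} gives a report of the root that
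yields outcome $l$ at $u$ and outcome $k$ at $u'$.
Then~\eqref{eq:wmon} for the leaf gives $\ell(u')\le\ell(u)$.

For real $w\in\ell(I\times J)$, define
$\hat g(w)=\inf\{g(u):\ell(u)>w\}$. This function is finite and
nondecreasing. By~\eqref{eq:order}, $g(u_j)\to\hat g(w)$ whenever
$\ell(u_j)$ strictly decreases to $w$. Also,
\begin{equation}\label{eq:sandwich}
\hat g(w)\le g(u)\le\hat g(\ell(u))\qquad\text{whenever }w<\ell(u).
\end{equation}
Approaching a real point $(y,z)\in I\times J$ from above through
rational points, we get
\[
\hat\pi_1(y)+\hat b(z)=\hat\pi_2(y+z).
\]
Consequently, whenever $h>0$, $y,y+h\in I$ and $z,z+h\in J$,
\[
\hat\pi_1(y+h)-\hat\pi_1(y)=\hat b(z+h)-\hat b(z).
\]
The common value depends only on $h$. As a function of $h$ on
$(0,\min(|I|,|J|))$ it is nonnegative and additive, so it equals
$\lambda h$ for some $\lambda\ge0$. Thus $\hat\pi_1$ and $\hat b$ are
affine with slope $\lambda$. Since they are continuous,
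\eqref{eq:sandwich} gives $\pi_1(y,z)=\hat\pi_1(y)$ and
$b(y,z)=\hat b(z)$.
\end{proof}

\section{Lower Bound}\label{sec:lb}

Section~\ref{sec:construction} describes the instances.
Section~\ref{sec:slices} applies the characterization to the root and
one leaf, and Section~\ref{sec:linear} combines the resulting affine
functions. Section~\ref{sec:main} proves the locality property and the
two main theorems.

\subsection{The construction}\label{sec:construction}

A \emph{base instance} consists of a set $G$ of $m$ elements, a
partition $G_1,\dots,G_n$ of $G$, and a family $\X$ of nonempty
subsets of $G$. We require that no member of $\X$ contains another,
and that every $G_i$ meets some member of $\X$. Given integer weights
$1\le w_e\le W$, we want to compute $\min_{X\in\X}w(X)$.

The \emph{extended instance} has $n$ leaves and a root. Leaf $i$ owns
$G_i$ and a twin element $p_i$. The root owns two elements $r_1,r_2$.
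With $P=\{p_1,\dots,p_n\}$, the solutions are of three types:
\[
\text{type 0: }X\cup P\ \ (X\in\X),\qquad
\text{type 1: }\{r_1\}\cup P,\qquad
\text{type 2: }\{r_2\}.
\]
We write $x_e$ for the cost of $e\in G$, $z_i$ for the cost of $p_i$,
and $t_k$ for the cost of $r_k$. Fix an integer $\rho\ge1$ and set
\[
\delta=\frac1{8\rho^2nm},\qquad
\eta=\frac{\delta}{2\rho n},\qquad
\varepsilon=2\rho nm\delta=\frac1{4\rho},\qquad
K=5\rho W,\qquad H=\rho(mK+1).
\]

\begin{definition}[Restricted reports and regular mechanisms]
Reports are \emph{restricted} if they are rational and satisfy
$t_1,t_2>0$, $z\in(0,\eta)^n$ and $x\in(\delta,H]^G$. A mechanism on
restricted reports is \emph{regular} if it is truthful and always buys
a solution of one of the three types, at cost at most $\rho$ times
that of the cheapest such solution.
\end{definition}

Fix a regular mechanism. Up to and including
Theorem~\ref{thm:reduction}, all reports are restricted.

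\begin{definition}[Forcing]
For $X\in\X$, the vector $x$ \emph{forces} $X$ if $x_e<K$ for $e\in X$
and $x_e=H$ for $e\notin X$.
\end{definition}

If all elements of some $X\in\X$ cost less than $K$, then $X\cup P$
costs less than $H/\rho$, and no element of cost $H$ is bought. In
particular, when $x$ forces $X$, the only solution of type~0 that can
be bought is $X\cup P$.

\subsection{From twin elements to affine prices}\label{sec:slices}

We regard the three types as the root's three outcomes. Her prices are
now functions of $(x,z)$, and we again write $b=\pi_2-\pi_1$.

\begin{lemma}\label{lem:prices}
For every $(x,z)$ the root can obtain all three types. With
$x^*=\min_{X\in\X}x(X)$, her prices satisfy
\[
0<\pi_1\le\pi_2\le\rho(x^*+n\eta),\qquad
b\le\rho n\eta,\qquad
x^*\le\rho(\pi_1+n\eta).
\]
\end{lemma}

\begin{proof}
Sufficiently large $t_1,t_2$ give type~0, and sufficiently small
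$t_1=t_2$ give type~2. For $t_1=n\eta$ and $t_2>\delta$, type~1 costs
less than $\delta/\rho$ and the other types cost more than $\delta$,
so type~1 is bought. Hence the prices are defined, $\pi_2\ge\pi_1$,
and $\pi_1\ge n\eta>0$.

The remaining bounds follow by taking limits in these three
observations.
\begin{itemize}
\item If $t_1>\pi_1$ and $t_2<\pi_2$, type~2 is bought, so
$t_2\le\rho(x^*+n\eta)$.
\item If $t_2<b$, type~2 is bought for every $t_1>0$, so
$t_2\le\rho(t_1+n\eta)$.
\item If $t_1>\pi_1$ and $t_2>\pi_2$, type~0 is bought, so
$x^*\le\rho(t_1+n\eta)$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:mono}
Suppose that $z_i<z'_i$ for every $i$. Then
\begin{enumerate}
\item[(a)] $b(x,z)\le b(x',z')$ for all $x,x'$;
\item[(b)] $\pi_2(x,z)\le\pi_2(x',z')$ whenever $x\le x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Change the reports one leaf at a time, and suppose that the quantity
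in question decreases when leaf $i$ changes hers. By
Lemma~\ref{lem:separate}, some report of the root yields type~2 before
this change, and afterwards yields type~1 in case~(a) or type~0 in
case~(b). The bundle of leaf $i$ is empty before the change.
Afterwards it is $\{p_i\}$ in case~(a), and it contains $p_i$ in
case~(b). In both cases the new bundle costs strictly more under the
new report than under the old one. This contradicts~\eqref{eq:wmon}.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $x$ force $X$, and let $e\in X\cap G_i$. Vary
$(x_e,z_i)\in(\delta,K)\times(0,\eta)$ and fix all other costs of the
leaves. Then $\pi_1$ is an affine function of $x_e$ alone, and $b$ is
an affine function of $z_i$ alone. The two slopes are equal and lie in
$[0,\rho n]$.
\end{lemma}

\begin{proof}
The only possible solutions are $X\cup P$, $\{r_1\}\cup P$ and
$\{r_2\}$. The prices are ordered by Lemma~\ref{lem:prices}. Hence
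Theorem~\ref{thm:char} applies to the root and leaf $i$, with
$y=x(X\cap G_i)$. The slope is at most $\rho n$ because $b$ stays in
$[0,\rho n\eta]$ while $z_i$ ranges over an interval of length $\eta$.
\end{proof}

\subsection{Linearity}\label{sec:linear}

So far the slopes may depend on which solution is forced. The next
lemma removes this dependence.

\begin{lemma}\label{lem:psi}
There is a polynomial $\psi$, affine in each variable, such that
$b(x,z)=\psi(z)$ for all $(x,z)$.
\end{lemma}

\begin{proof}
For each leaf $i$, fix a vector $x^i$ that forces a member of $\X$
meeting $G_i$. By Lemma~\ref{lem:slice}, $b(x^i,z)$ is affine in
$z_i$, with slope in $[0,\rho n]$.

Take any $x,x',z$ and a sufficiently small rational $\theta>0$.
Starting from $(x,z)$, perform the following two steps for
$i=1,\dots,n$ in turn.
\begin{enumerate}
\item Replace the costs on $G$ by $x^i$ and add $\theta$ to every twin
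cost. By Lemma~\ref{lem:mono}(a), $b$ does not decrease.
\item Subtract $(n+1)\theta$ from the cost of $p_i$. This decreases
$b$ by at most $\rho n(n+1)\theta$.
\end{enumerate}
Finally, replace the costs on $G$ by $x'$ and add $\theta$ to every
twin cost once more. The twin costs are back at $z$, and so
\[
b(x',z)\ge b(x,z)-\rho n^2(n+1)\theta.
\]
Letting $\theta\to0$ and exchanging $x$ and $x'$ shows that $b$
depends only on $z$. Evaluating it at $x^i$ shows that it is affine in
$z_i$. A function on a box that is affine in each variable is a
polynomial, by interpolation in one variable at a time.
\end{proof}

Define the \emph{weight} of leaf $i$ by
$\lambda_i(z)=\partial\psi(z)/\partial z_i$, and put
$\lambda_e=\lambda_i$ for $e\in G_i$. The weights are continuous in
$z$ and do not depend on $x$.

\begin{lemma}\label{lem:linear}
The weights satisfy $1/(2\rho)\le\lambda_i(z)\le\rho n$. If $x$ forces
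$X$, then
\[
\Bigl|\pi_1(x,z)-\sum_{e\in X}\lambda_e(z)x_e\Bigr|\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:slice} gives $0\le\lambda_i(z)\le\rho n$. Fix $X$ and
$z$, and let $x$ range over the vectors that force $X$. By
Lemmas~\ref{lem:slice} and~\ref{lem:psi}, $\pi_1$ is affine in each
$x_e$, $e\in X$, with slope $\lambda_e(z)$, whatever the other
coordinates are. Therefore
\[
\pi_1(x,z)=\gamma+\sum_{e\in X}\lambda_e(z)x_e,
\]
where $\gamma$ depends only on $X$ and $z$. Let all $x_e$, $e\in X$,
decrease to $\delta$. Lemma~\ref{lem:prices} gives
\begin{equation}\label{eq:gamma}
0\le\gamma+\delta\sum_{e\in X}\lambda_e(z)
\le\rho(m\delta+n\eta)\le\varepsilon.
\end{equation}
Since $0\le\delta\sum_{e\in X}\lambda_e(z)\le\rho nm\delta\le\varepsilon$,
we obtain $|\gamma|\le\varepsilon$.

For the lower bound on $\lambda_i$, choose $X$ containing an element
$e\in G_i$. Set $x_e=1$ and let the other costs in $X$ decrease to
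$\delta$. By~\eqref{eq:gamma}, the limit of $\pi_1$ is at most
$\lambda_i(z)+\varepsilon$. Here $x^*\ge1$, so Lemma~\ref{lem:prices}
gives $\pi_1\ge1/\rho-n\eta\ge1/\rho-\varepsilon$. Hence
$\lambda_i(z)\ge1/\rho-2\varepsilon=1/(2\rho)$.
\end{proof}

\subsection{The main theorem}\label{sec:main}

We now let all the solutions of the base instance compete. Write
\[
\Opt_z(x)=\min_{X\in\X}\sum_{e\in X}\lambda_e(z)x_e.
\]
The locality property says that the root's price is governed by the
best single solution. The mechanism cannot use the costs of the other
elements to conceal its value.

\begin{lemma}[Locality]\label{lem:local}
For every $x\in(\delta,K)^G$ and every $z$,
\[
|\pi_1(x,z)-\Opt_z(x)|\le\varepsilon.
\]
\end{lemma}

\begin{proof}
We bound $\pi_2=\psi+\pi_1$ from both sides. Let $\theta>0$ be a
sufficiently small rational.

For the upper bound, let $X$ attain $\Opt_z(x)$. Obtain $x'$ by
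raising every cost in $G\setminus X$ to $H$, and put $z'=z+\theta\one$.
By Lemmas~\ref{lem:mono}(b) and~\ref{lem:linear},
\[
\pi_2(x,z)\le\pi_2(x',z')
\le\psi(z')+\sum_{e\in X}\lambda_e(z')x_e+\varepsilon.
\]
Letting $\theta\to0$ gives $\pi_1(x,z)\le\Opt_z(x)+\varepsilon$.

For the lower bound, fix the root's report at $t_1=H$ and any rational
$t_2>\pi_2(x,z)$. Since $\pi_1(x,z)<H$, the mechanism buys a solution
of type~0. We modify the leaves' reports while maintaining two
properties:
\begin{enumerate}
\item[(i)] each element of $G$ has either its original cost or cost
$H$;
\item[(ii)] the mechanism buys a solution $X\cup P$ of type~0, and all
elements of $X$ have their original costs.
\end{enumerate}
Suppose that some $e\in G\setminus X$ still has its original cost, and
let $i$ be its owner. Raise the cost of $e$ to $H$ and, at the same
time, lower the cost of $p_i$ by $\theta$. By Lemma~\ref{lem:tool},
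the element $p_i$ is still bought, so the new solution is not of
type~2. The old solution still costs less than $H/\rho$, so the new
one contains no element of cost $H$. In particular it does not contain
$r_1$. Thus both properties persist, although $X$ may change.

After at most $m$ steps we reach reports $(x',z')$ such that $x'$
forces the current $X$ and $\|z'-z\|_\infty\le m\theta$. Since type~0
is bought, Lemma~\ref{lem:linear} gives
\[
t_2\ge\pi_2(x',z')
\ge\psi(z')+\sum_{e\in X}\lambda_e(z')x_e-\varepsilon
\ge\psi(z')+\Opt_{z'}(x)-\varepsilon.
\]
The last expression is continuous in $z'$. Let $\theta\to0$, and then
let $t_2$ decrease to $\pi_2(x,z)$. This gives
$\pi_1(x,z)\ge\Opt_z(x)-\varepsilon$.
\end{proof}

\begin{theorem}\label{thm:reduction}
Given oracle access to the solutions bought by a regular mechanism,
one can compute $\min_{X\in\X}w(X)$ exactly in time polynomial in $m$,
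$\log W$ and $\log\rho$.
\end{theorem}

\begin{proof}
For $x\in(\delta,K)^G$, both prices lie in $(0,H)$. Set one cost of
the root to $H$ and vary the other cost $t_k$. The mechanism buys
type~$k$ if $t_k<\pi_k$, and type~0 if $t_k>\pi_k$. Binary search
therefore finds either price within an error $\sigma$ using
$O(\log(H/\sigma))$ queries.

Let $z=(\eta/2)\one$, and obtain $z^i$ from $z$ by adding $\eta/4$ to
coordinate $i$. As $\psi$ is affine in each variable,
\[
\lambda_i(z)=\frac4\eta\bigl(\psi(z^i)-\psi(z)\bigr).
\]
We evaluate $\psi=\pi_2-\pi_1$ by binary search at $x=\one$. Since
$\lambda_i(z)\ge1/(2\rho)$, polynomially many bits of precision give
positive rationals $\mu_i$ with
\[
|\lambda_i(z)/\mu_i-1|\le\frac1{8mW}.
\]

Now set $x_e=w_e/\mu_i$ for $e\in G_i$. Each $\mu_i$ is within a
factor two of $\lambda_i(z)$, so these costs lie in
$[1/(2\rho n),\,4\rho W]\subset(\delta,K)$. For every $X\in\X$,
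\[
\Bigl|\sum_{e\in X}\lambda_e(z)x_e-w(X)\Bigr|\le\frac18.
\]
By Lemma~\ref{lem:local}, $\pi_1(x,z)$ is within
$1/8+\varepsilon\le3/8$ of the integer $\min_Xw(X)$. Compute it within
$1/16$ and round.
\end{proof}

In both applications we may take $c$ to be a positive integer. We set
$\rho=2^{N^c}$, where $N$ counts the elements of the instance given to
the mechanism. Then $\log\rho$ is polynomial in the size of the base
instance.

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Take a knapsack instance with capacity $D$, sizes $d_1,\dots,d_k\le D$
and positive integer values $v_1,\dots,v_k$. Create vertices
$u_0,\dots,u_k$ and two edges from $u_{j-1}$ to $u_j$ for each $j$.
One has delay $d_j$ and weight $1$. The other has delay $0$ and weight
$1+v_j$. Each of these $n=2k$ edges belongs to a different leaf.

Let $\X$ consist of the paths from $u_0$ to $u_k$ of delay at most
$D$. They all have $k$ edges, and every edge lies on one of them, so
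this is a base instance. Its minimum weight is $k+\sum_jv_j$ minus the
knapsack optimum.

Append the path $p_1,\dots,p_n$ from $u_k$ to a new sink. Add the edge
$r_1$ from $u_0$ to $u_k$ and the edge $r_2$ from $u_0$ to the sink.
All new edges have delay zero, and the source is $u_0$. The network is
series-parallel, and every agent owns two edges. Its feasible paths
are exactly the solutions of the three types. A truthful
$\rho$-approximate mechanism is therefore regular. If it is
polynomial-time, Theorem~\ref{thm:reduction} solves knapsack in
polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fl}]
Take a graph without isolated vertices. Its edges are the
\emph{original clients}. Each vertex is a facility that can serve its
incident edges, and it belongs to a separate leaf. Let $\X$ be the set
of solutions of this facility location instance. Two distinct
assignments use incomparable sets of service elements, and every
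facility is used by some assignment, so this is a base instance. With
all weights equal to one, its minimum weight is the number of edges
plus the size of a minimum vertex cover.

For each leaf $i$, add a twin client and a second facility that can
serve only this client. Its opening cost is $z_i$ and its service cost
is zero. These two elements are always bought together, and they play
the role of $p_i$. The root owns a facility $R_1$ that can serve all
original clients and a facility $R_2$ that can serve all clients.
Their opening costs are $t_1,t_2$, and we fix their reported service
costs at zero. Every client can use at most four facilities.

This instance also has solutions in which the root serves only some of
the clients that she could. We show that a truthful $\rho$-approximate
mechanism never buys these on restricted reports. Let $A$ be the
root's bundle, let $q$ be the number of clients, and let $\theta>0$ be
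a small rational.

Suppose first that $R_2$ is open. Lower its opening cost to $\theta$,
halve the opening cost of $R_1$ if $R_1$ is open, and add $\theta$ to
the cost of each element of the root outside $A$. The optimum is now
at most $(q+1)\theta$. By Lemma~\ref{lem:tool}, the root's new bundle
is a subset of $A$ and has the same open facilities. If $R_1$ was
open, the new solution costs at least $t_1/2$. If some client was
served by a leaf, it still is, at cost at least
$\min(\delta,z_1,\dots,z_n)$. Either possibility contradicts the ratio
for small $\theta$. So $R_2$ served all clients, which is type~2.

Suppose next that $R_1$ is open and $R_2$ is not. Lower the opening
cost of $R_1$ to $\theta$, and add $\theta$ to the cost of each
element of the root outside $A$. The optimum is now at most
$(q+1)\theta+n\eta$, and the root's new bundle is again a subset of
$A$. If an original client was served by a leaf, the new solution
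costs more than $\delta=2\rho n\eta$, a contradiction for small
$\theta$. So $R_1$ served all original clients, which is type~1.

If neither facility is open, the solution is of type~0. The mechanism
is therefore regular. If it is polynomial-time,
Theorem~\ref{thm:reduction} computes the size of a minimum vertex
cover in polynomial time.
\end{proof}

\appendix

\section{Mechanisms that may buy redundant elements}

In this appendix the mechanism may buy any superset of a solution, and
the agents incur the cost of everything bought. A leaf can then keep
her twin during a takeover, and the argument of Section~\ref{sec:lb}
no longer applies. For agents with few elements, the lower bound is in
fact false in this model.

\begin{proposition}\label{prop:redundant}
Consider monopoly-free instances in which every agent owns at most $r$
elements, and in which one can test in polynomial time whether a set
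contains a solution. If supersets may be bought, there is a
deterministic truthful mechanism with ratio $N+1$ whose running time
is $2^r$ times a polynomial.
\end{proposition}

\begin{proof}
For $S\subseteq E_i$, let $\tau_i(S)$ be the least $\tau\ge0$ such
that $S\cup\{e\notin E_i:c_e\le\tau\}$ contains a solution. This
number is finite, nonincreasing in $S$, and independent of the report
of agent $i$. From each agent $i$, buy a set $S_i$ that minimizes
\[
c(S)+|E_i\setminus S|\,\tau_i(S),
\]
choosing one of largest cardinality among the minimizers. Pay her
$|E_i|\tau_i(\emptyset)-|E_i\setminus S_i|\tau_i(S_i)$. She receives a
best bundle at prices that she cannot affect, so the mechanism is
truthful. Enumerating the subsets gives the running time.

The set $S_i$ contains every $e\in E_i$ with $c_e\le\tau_i(S_i)$,
because adding such an element cannot increase the objective. Choose
an agent $j$ with the smallest value $\tau_j(S_j)$. All elements of
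the other agents that cost at most $\tau_j(S_j)$ are bought. Together
with $S_j$, they contain a solution.

Finally, let $O$ be an optimal solution. Since
$\tau_i(O\cap E_i)\le c(O)$, we have
$c(S_i)\le c(O\cap E_i)+|E_i|\,c(O)$. Summing over the agents gives
the ratio.
\end{proof}

Redundancy does not help when one agent owns a hard instance. The
following observation applies the argument of~\cite{NR07} to a single
agent, and it may be folklore.

\begin{proposition}\label{prop:large}
Let $c$ be any constant. Unless $\mathrm{P}=\mathrm{NP}$, no
deterministic truthful polynomial-time mechanism for Steiner tree with
two agents has ratio $\rho=2^{N^c}$, even if supersets may be bought.
\end{proposition}

\begin{proof}
The first agent owns the edge set $G$ of a given instance, with
positive integer costs $w$. The second owns a parallel copy of each
edge, at cost greater than $\rho\,w(G)$. The mechanism buys a set
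$A\subseteq G$ that connects the terminals. Let $O\subseteq G$ be an
optimal tree. Suppose that the first agent instead reports zero on $O$
and $\theta w$ elsewhere, with $\theta>0$. The optimum is then zero,
so her bundle $A'$ is contained in $O$. By~\eqref{eq:wmon},
$w(A)\le w(A')+\theta w(G)\le w(O)+\theta w(G)$. Letting $\theta\to0$
shows that $A$ is optimal.
\end{proof}

\end{document}
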